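\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\epsilon}

\begin{document}
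\title{Boshernitzan's problem for sparse sets of multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Einsiedler, Fishman and Shapira proved that the multiples $nx$ of an irrational number cannot all have partial quotients eventually bounded by the same constant $M$. We show that only $O(N/\log N)$ of the first $N$ multiples can, for every irrational $x$. We also show that their theorem remains true when $n$ is restricted to the shifted primes $p-1$, to the products of two primes, to an integer Cantor set, or to the $k$-th powers. The last case answers a question left open in their paper. The main tool is a bilinear estimate: apart from very few $n\le N$, only boundedly many primes $p\le N^\eta$ make the partial quotients of $npx$ eventually at most $M$. It is proved by combining entropy with expansion in $\SL_2(\bZ/m\bZ)$.
\end{abstract}
\maketitle

\section{Introduction}

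\subsection{Preface}
For an irrational number $x$, let $c(x)$ be the upper limit of its partial quotients. If $c(x)$ is finite, so is $c(nx)$ for every $n\in\bN$. Boshernitzan conjectured that nevertheless
\begin{equation}\label{efs}
\sup_{n\in\bN}c(nx)=\infty ,
\end{equation}
and this was proved by Einsiedler, Fishman and Shapira \cite[Theorem 1.11]{EFS}. Unlike most applications of diagonal actions to Diophantine approximation, \eqref{efs} has no exceptional set.

One would like to know which multipliers are really needed in \eqref{efs}. The $p$-adic Littlewood conjecture of de Mathan and Teuli\'e \cite{MT} is an extreme question of this kind, and it is known outside a set of $x$ of dimension zero \cite{EK}. The proof of \eqref{efs} averages over the whole multiplicative semigroup $\bN$ and applies Lindenstrauss's adelic unique ergodicity theorem \cite{L2}. It gives no rate, and it breaks down already for the multipliers $n^k$ with $k\ge2$. That case is left open in \cite[Remark 5.3]{EFS}.

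More is known under hypotheses on $x$. Quadratic irrationals were studied by Aka and Shapira \cite{AS}. Badziahin, Bugeaud, Einsiedler and Kleinbock showed that $c(nx)\to\infty$ when some tail of the continued fraction of $x$ is a recurrent word \cite[Theorem 3.3]{BBEK}. Under a positive entropy assumption, Aka and Gonen Cohen \cite{AG} recently found prescribed patterns in the expansion of $nx$ for a set of $n$ of positive lower density.

In this paper nothing is assumed about the continued fraction of $x$. We prove \eqref{efs} along many sparse sets of multipliers, among them every set that is denser than the primes.

\subsection{Exceptional multipliers}
\begin{definition}
For irrational $x$ and $M\ge1$, the set of exceptional multipliers is
$$E(x,M)=\{n\in\bN: c(nx)\le M\}.$$
A set $\cN\subset\bN$ is a Boshernitzan set if $\sup_{n\in\cN}c(nx)=\infty$ for every irrational $x$.
\end{definition}

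\begin{definition}
A set $\cA\subset\bN$ has polynomial size if, for some $\theta>0$, there are infinitely many $N$ with $|\cA\cap[1,N]|>N^\theta$.
\end{definition}

If $x$ is quadratic, then $E(x,M)$ is finite by \cite[Theorem 3.3]{BBEK}. We therefore adopt the following convention: \emph{from now on $x$ is an arbitrary irrational number which is not quadratic}. No constant in the paper depends on $x$.

\subsection{Statements of results}
\begin{theorem}\label{count}
For every $M$ there is a constant $C$ such that for all $x$ and all $N\ge2$,
$$|E(x,M)\cap[1,N]|\le C\frac{N}{\log N}.$$
\end{theorem}

Translates of the primes are too sparse for Theorem~\ref{count} to apply, but they too contain few exceptional multipliers.

\begin{theorem}\label{shifted}
For every $M$ and every integer $h\ne0$ there is a constant $C$ such that for all $x$ and all $N\ge3$,
$$|\{p\le N \text{ prime}: p+h\in E(x,M)\}|\le C\frac{N\log\log N}{(\log N)^2}.$$
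\end{theorem}

Both theorems are consequences of the following bilinear estimate, which is our main result.

\begin{theorem}\label{bilinear}
For every $M$ and $\theta>0$ there are $r\in\bN$ and $\eta>0$ with the following property. For all $x$ and $N$, and all primes $p_0<p_1<\dots<p_r\le N^\eta$,
$$|\{n\le N: np_0,\,np_1,\dots,np_r\in E(x,M)\}|\le N^\theta .$$
\end{theorem}

There is a companion statement for geometric progressions.

\begin{theorem}\label{progressions}
For every $M$, $\theta>0$ and integer $b\ge2$ there are $r$ and $N_0$ such that for all $x$ and all $N\ge N_0$,
$$|\{n\le N: n,\,nb,\dots,nb^r\in E(x,M)\}|\le N^\theta .$$
\end{theorem}

The four parts of the next corollary follow at once from the four theorems, in the same order.

\begin{corollary}\label{sets}
The following are Boshernitzan sets.
\begin{enumerate}
\item Any $\cN$ with $\limsup_{N}|\cN\cap[1,N]|\,(\log N)/N=\infty$, for example the set of products of two primes.
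\item The positive integers $p+h$ with $p$ prime, for any fixed $h\ne0$.
\item The product set $\cA\cP$, where $\cA$ is any set of polynomial size and $\cP$ is any infinite set of primes.
\item Any set of polynomial size which is closed under multiplication by some $b\ge2$. Examples are the $k$-th powers for every $k$, and the positive integers whose digits in base $b$ lie in a given set $D$ with $0\in D$ and $|D|\ge2$.
\end{enumerate}
\end{corollary}

We outline the proof of Theorem~\ref{bilinear}. Each exceptional multiplier gives a bounded geodesic on the modular surface. A family of $N^\theta$ such geodesics has positive entropy, even if each member has entropy zero. The geodesic of $np_i$ is a lift of the geodesic of $np_0$, and the lifts are recorded by a point $\xi\in\prod_i\bP^1(\bF_{p_i})$. If the number of primes used is chosen well, $\xi$ is almost independent of the segment of geodesic beneath it. Expansion then forces $\xi$ to have almost maximal entropy. On the other hand, few values of $\xi$ give bounded lifts.

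Theorem~\ref{bilinear} is proved in \S\ref{sec bilinear}, and Theorems~\ref{count} and~\ref{shifted} are deduced from it in \S\ref{sec count}. Theorem~\ref{progressions} is proved in \S\ref{sec progressions}.

\begin{remarks}\quad
\begin{enumerate}
\item Theorem~\ref{bilinear} gives a power saving for integers with a prime factor of intermediate size; see \eqref{saving}. The bound in Theorem~\ref{count} is the number of integers that have no small prime factor, about which the method says nothing. In particular we do not prove that the primes form a Boshernitzan set, and we prove nothing new about the conjecture of de Mathan and Teuli\'e.
\item Only Theorem~\ref{progressions} uses measure rigidity, namely Lindenstrauss's theorem \cite{L1} in the form employed in \cite{EFS}. The main input to the other three is Varj\'u's flattening theorem \cite{V}, which builds on \cite{He}, \cite{BG} and \cite{BGS}. Expansion has been applied to bounded partial quotients before, most recently by Shkredov \cite{Sh} and Zhang \cite{Z} in their work on Zaremba's conjecture.
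\item Two further ideas are borrowed. Obtaining positive entropy from the separation of Hecke translates goes back to Bourgain and Lindenstrauss \cite{BL}, and Einsiedler and Fish \cite{EF} used it for semigroups of polynomial size acting on the circle. Our choice of the number of primes is a variant of Tao's entropy decrement argument \cite{T}.
\end{enumerate}
\end{remarks}

\section{Preliminaries}\label{prelim}
Throughout, $M$ is fixed and $E=E(x,M)$. Vectors carry the Euclidean norm and matrices the operator norm. Lemmas~\ref{bounded}, \ref{hecke} and~\ref{subgroups} are proved by standard methods in Appendix~\ref{appendix}.

\subsection{The space of lattices}
Let $\Ga=\SL_2(\bZ)$, and let $X=\SL_2(\bR)/\Ga$ be the space of unimodular lattices in $\bR^2$, with invariant probability measure $m_X$. For $\rho>0$, let $K_\rho\subset X$ be the compact set of lattices with no nonzero vector shorter than $\rho$. Put
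$$a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_y=\begin{pmatrix}1&-y\\0&1\end{pmatrix}.$$
Let $\Lam=u_x\bZ^2=\{(k-qx,q):k,q\in\bZ\}$, and let $\Lam_n\subset\Lam$ be the sublattice of index $n$ defined by $n\mid q$. Set
\begin{equation}\label{Delta}
\Delta_n(t)=n^{-1/2}a_t\Lam_n=a_{t-\frac12\log n}\,u_{nx}\bZ^2\in X .
\end{equation}

\begin{lemma}\label{bounded}
Let $K=K_\rho$ with $\rho=(M+2)^{-1/2}$. If $n\in E$, then $\Delta_n(t)\in K$ for all sufficiently large $t$.
\end{lemma}

\subsection{Coding bounded orbits}\label{coding}
Each lattice in $K$ equals $g\bZ^2$ for some $g\in\SL_2(\bR)$ with $\|g\|=\|g^{-1}\|\le C_0$, where $C_0$ depends only on $M$. For $n\in E$ and large integers $t$, choose such a matrix $g_n(t)$ for $\Delta_n(t)$. For integers $v\ge0$ define
$$\ga_n(t,v)=g_n(t+v)^{-1}a_v\,g_n(t)\in\Ga .$$
Then $\ga_n(t,v+v')=\ga_n(t+v,v')\ga_n(t,v)$. The matrices $\ga_n(t,1)$ lie in a finite set $F\subset\Ga$ depending only on $M$. Fix $A\ge1$ with $|F|\le e^A$. We write
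$$w_n(t,v)=\big(\ga_n(t,1),\dots,\ga_n(t+v-1,1)\big)\in F^v .$$
This word determines $\ga_n(t,s)$ for all $0\le s\le v$.

\subsection{Hecke neighbours}
A lattice has $p+1$ sublattices of prime index $p$. Few of them can stay in a compact set for a time comparable to $\log p$.

\begin{lemma}\label{hecke}
For every $\rho>0$ there is $\sigma\in(0,1)$ such that the following holds for all sufficiently large primes $p$ and all $\Delta\in X$. At most $p^{1-\sigma}$ sublattices $\Delta'\subset\Delta$ of index $p$ satisfy $p^{-1/2}a_s\Delta'\in K_\rho$ for all $0\le s\le3\log p$.
\end{lemma}

\subsection{Entropy}
We write $H$ for Shannon entropy and $I$ for mutual information. Besides the chain rule we use two facts. First, suppose $Y$ and $Y'$ take values in a set of size $e^B$ and their laws are within $\eps$ in total variation. Then Fano's inequality gives
\begin{equation}\label{fano}
|H(Y)-H(Y')|\le\eps B+\log2 .
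\end{equation}
Second, suppose the event $\cG$ is determined by $Y$, and let $I_\cG$ denote mutual information for the law conditioned on $\cG$. Then
\begin{equation}\label{condition}
\Pr(\cG)\,I_\cG(Y;Z)\le I(Y;Z\mid 1_\cG)\le I(Y;Z).
\end{equation}

\subsection{Expansion}
For square-free $m$, put $G_m=\SL_2(\bZ/m\bZ)$ and $\Xi_m=\prod_{p\mid m}\bP^1(\bF_p)$. The group $\Ga$ acts transitively on $\Xi_m$ through $G_m$. The following is \cite[Theorem 3]{V} for the groups $G_m$, which are shown in \cite{V} to satisfy its assumptions.

\begin{theorem}[Varj\'u]\label{varju}
For every $\eps>0$ there are $\delta,C,P>0$ such that the following holds. Let $m$ be square-free with all prime factors larger than $P$. Let $\omega$ be a probability measure on $G_m$ such that $\|\omega\|_2>|G_m|^{-1/2+\eps}$, and such that $\omega(gS)<[G_m:S]^{-\eps}$ for all $g\in G_m$ and all proper subgroups $S$. Then $\|\omega*\omega\|_2\le C\|\omega\|_2^{1+\delta}$.
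\end{theorem}

Fix a finite symmetric generating set $\Sigma\ni1$ of $\Ga$. Let $|\ga|$ be the word length, and fix $D\ge1$ with $\|\ga\|\le e^{D|\ga|}$. Let $\lambda$ be the regular representation of $\Ga$, and let $\chi$ be the uniform measure on $\Sigma$. Since $\Ga$ is not amenable, $\|\lambda(\chi)\|<1$. Since $\Ga$ is virtually free, it satisfies Haagerup's inequality \cite{Ha}, \cite{J}: with an absolute constant $C$,
\begin{equation}\label{haagerup}
\|\lambda(\mu)\|\le C(1+R)^C\|\mu\|_2\quad\text{if $\mu$ is supported on }\{|\ga|\le R\}.
\end{equation}

For a subgroup $S<G_m$, let $d(S)$ be the product of the primes $p\mid m$ for which $S$ does not project onto $\SL_2(\bF_p)$.

\begin{lemma}\label{subgroups}
There are absolute constants $c_0,P>0$ with the following property. Let $m$ be square-free with all prime factors larger than $P$, and let $S<G_m$ be a proper subgroup. Then $d(S)\ge[G_m:S]^{c_0}$. Moreover, a probability measure $\omega$ on $\Ga$ supported on $\{\|\ga\|\le d(S)^{1/1000}\}$ gives mass at most $24\|\lambda(\omega)\|$ to the preimage of any coset $gS$.
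\end{lemma}

\section{Proof of Theorem \ref{bilinear}}\label{sec bilinear}

\subsection{Preparations}
We begin by showing that the orbits of distinct exceptional multipliers separate. This is the only place where we use that $x$ is not quadratic.

\begin{lemma}\label{separation}
Let $N$ be large in terms of $M$, and let $\ell=\lceil4\log N\rceil$. There are arbitrarily large integers $t$ for which the matrices $\ga_n(t,\ell)$, $n\in E\cap[1,N]$, are pairwise distinct.
\end{lemma}

\begin{proof}
Suppose that $\ga_n(t,\ell)=\ga_{n'}(t,\ell)$ with $n\ne n'$, and put $Y=g_{n'}(t)g_n(t)^{-1}$. Then $a_\ell Ya_{-\ell}=g_{n'}(t+\ell)g_n(t+\ell)^{-1}$, so both $Y$ and $a_\ell Ya_{-\ell}$ have norm at most $C_0^2$.

The matrix $W=\sqrt{n'/n}\;a_{-t}Ya_t$ maps $\Lam_n$ onto $\Lam_{n'}$. It is not scalar, because these two lattices are different and meet the horizontal axis in the same subgroup $\bZ\times\{0\}$. As $n\Lam\subset\Lam_n$, the matrix $nW$ is an endomorphism of $\Lam$. Hence $2nW-\operatorname{tr}(nW)$ is a nonzero traceless endomorphism of $\Lam$. Dividing it by an integer, we obtain a primitive traceless endomorphism $Z_t=(z_{ij})$ of $\Lam$ with
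\begin{equation}\label{small}
|z_{11}|\le B,\qquad |z_{12}|\le Be^{-2(t+\ell)},\qquad|z_{21}|\le Be^{2t},\qquad B=4C_0^2N .
\end{equation}

If the lemma fails, such a $Z_t$ exists for every large $t$. Let $s=t+\ell/2$. By \eqref{small}, the matrix $a_s(Z_tZ_{t+1}-Z_{t+1}Z_t)a_{-s}$ has norm $O(B^2e^{-\ell})=O_M(N^{-2})$. It is an endomorphism of $a_s\Lam$. Since $n\Lam\subset\Lam_n\subset\Lam$ and $\Delta_n(s)\in K$, the lattice $a_s\Lam$ has two independent vectors of norm $O_M(N^{1/2})$ and no nonzero vector shorter than $((M+2)N)^{-1/2}$. For large $N$ the endomorphism must therefore vanish.

Commuting nonzero traceless $2\times2$ matrices are proportional, so $Z_{t+1}=\pm Z_t$ for all large $t$. Letting $t\to\infty$ in \eqref{small} gives $z_{12}=0$. Thus $u_x^{-1}(0,1)=(x,1)$ is an eigenvector of the non-scalar integer matrix $u_x^{-1}Z_tu_x$. This is impossible, since $x$ is neither rational nor quadratic.
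\end{proof}

Given $N$, we fix a time $t_*$ as in Lemma~\ref{separation}, so large that $\Delta_n(t)\in K$ for all $n\in E\cap[1,N]$ and $t\ge t_*$. By the \emph{random time for $N$} we mean an integer $\tau$ chosen uniformly from $[t_*,t_*+\ell)$, independently of all other choices.

\begin{lemma}\label{entropy}
Let $N$ be large in terms of $M$, and let $\tau$ be the random time for $N$. Let $n$ be uniform on a subset of $E\cap[1,N]$ with at least $N^\theta$ elements. Then
$$H(\ga_n(\tau,v))\ge\theta v/10\qquad\text{for }1\le v\le\theta(\log N)/(4A).$$
\end{lemma}

\begin{proof}
For fixed $t$, put $H_t=H(\ga_n(t,v))$. Cut $[t_*,t_*+\ell]$ at the integers of one residue class $j$ modulo $v$. This writes $\ga_n(t_*,\ell)$ as a product of matrices $\ga_n(t,v)$ with $t\equiv j$ and at most two shorter factors. By Lemma~\ref{separation},
$$\theta\log N\le H(\ga_n(t_*,\ell))\le2Av+\sum_{\substack{t_*\le t<t_*+\ell\\ t\equiv j}}H_t .$$
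Summing over $j$ gives $\sum_tH_t\ge\frac12v\theta\log N$. The lemma follows, because $H(\ga_n(\tau,v))\ge\ell^{-1}\sum_tH_t$ and $\ell\le5\log N$.
\end{proof}

Next we turn Theorem~\ref{varju} into a statement about entropy.

\begin{proposition}\label{growth}
For all $R\ge1$ and $\alpha,\eps>0$ there are $\kappa\in(0,1)$ and $s,P\in\bN$ with the following property. Let $m>1$ be square-free with all prime factors larger than $P$, and let $v=\lfloor\kappa\log m\rfloor$. Let $(\ga,\xi)$ be a random element of $\Ga\times\Xi_m$ such that $|\ga|\le Rv$ and no value of $\ga$ has probability larger than $e^{-\alpha v}$. Then
$$H(\xi)\ge(1-\eps)\log m-s\big(I(\ga;\xi)+I(\ga;\ga\xi)\big).$$
\end{proposition}

\begin{proof}
The constant $P$ is chosen last, so we may assume that $v$ is large and that $\log m\le2v/\kappa$. Let $\mu$ be the law of $\ga$, let $\check\mu$ be the law of $\ga^{-1}$, and put $\nu=\check\mu*\mu$. Since $\|\mu\|_2^2\le e^{-\alpha v}$, \eqref{haagerup} gives $\|\lambda(\nu)\|\le e^{-\alpha v/2}$. Put $s_1=\lceil2/\kappa\rceil$, and let $\omega$ be the image of $\nu^{*s_1}*\chi^{*v}$ in $G_m$. The factor $\chi^{*v}$ is there to deal with subgroups of small index.

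\emph{Step 1: non-concentration.} Let $S<G_m$ be proper. Put $d=d(S)$, so that $d>P$, and put $R_1=2000DR$.

If $\log d\ge R_1v$, take $j=\lfloor(\log d)/(R_1v)\rfloor$. Then $1\le j\le s_1$, and $\nu^{*j}$ is supported on matrices of norm at most $e^{2DRvj}\le d^{1/1000}$. By Lemma~\ref{subgroups}, it gives each coset of $S$ mass at most $24e^{-\alpha vj/2}\le24d^{-\alpha/(4R_1)}$.

If $\log d<R_1v$, take $j=\lfloor(\log d)/R_1\rfloor\le v$. By the same lemma, $\chi^{*j}$ gives each coset of $S$ mass at most $24\|\lambda(\chi)\|^j$.

These bounds hold for all conjugates of $S$, so they survive convolution on either side with a probability measure. Since $d\ge[G_m:S]^{c_0}$, we conclude that
\begin{equation}\label{nonconc}
\omega(gS)<[G_m:S]^{-\eps_0}\quad\text{for all $g$ and all proper $S$}.
\end{equation}
Here $\eps_0\in(0,\eps/12]$ depends on $R$, $\alpha$ and $\eps$, but not on $\kappa$.

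\emph{Step 2: flattening.} All convolution powers of $\omega$ satisfy \eqref{nonconc}, and the case $S=\{1\}$ gives $\|\omega\|_2\le|G_m|^{-\eps_0/2}$. Repeated use of Theorem~\ref{varju} yields $J$, depending only on $\eps_0$, such that $\|\omega^{*J}\|_2\le|G_m|^{-1/2+\eps_0}$. By Cauchy--Schwarz and $|G_m|\le m^3$, we have $\omega^{*2J}\le m^{\eps/2}/|G_m|$ pointwise.

Since $1\in\Sigma$, we also have $\omega\ge|\Sigma|^{-v}\nu^{*s_1}$ on $G_m$. Choose $\kappa$ with $2J\kappa\log|\Sigma|\le\eps/2$, and put $s=2Js_1$. Then $\nu^{*s}\le m^\eps/|G_m|$ on $G_m$. As $|\Xi_m|\ge m$, it follows that
\begin{equation}\label{flat}
\nu^{*s}\{g:g\zeta=\zeta'\}\le m^{-1+\eps}\qquad\text{for all }\zeta,\zeta'\in\Xi_m .
\end{equation}

\emph{Step 3: comparison with a random walk.} We build a Markov chain which moves alternately forwards and backwards. Let $\xi_0$ have the law of $\xi$. For odd $i$, draw $\ga_i$ from the law of $\ga$ given $\xi=\xi_{i-1}$, and put $\xi_i=\ga_i\xi_{i-1}$. For even $i$, draw $\ga_i$ from the law of $\ga$ given $\ga\xi=\xi_{i-1}$, and put $\xi_i=\ga_i^{-1}\xi_{i-1}$.

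Each $\ga_i$ has law $\mu$, and $\xi_{2s}$ has the law of $\xi$. By the chain rule, the relative entropy of the law of $(\xi_0,\ga_1,\dots,\ga_{2s})$ with respect to the product of its marginals equals $s(I(\ga;\xi)+I(\ga;\ga\xi))$. Push both laws forward by the map
$$(\xi_0,\ga_1,\dots,\ga_{2s})\mapsto\ga_{2s}^{-1}\ga_{2s-1}\cdots\ga_2^{-1}\ga_1\xi_0 .$$
The first becomes the law of $\xi$. By \eqref{flat}, the second becomes a law with all atoms at most $m^{-1+\eps}$. The relative entropy of the images is therefore at least $(1-\eps)\log m-H(\xi)$. Relative entropy does not increase under a map, and the proposition follows.
\end{proof}

\subsection{Proof}
\begin{proof}[Proof of Theorem~\ref{bilinear}]
We first fix the constants. Let $\rho=(M+2)^{-1/2}$, and let $\sigma$ be given by Lemma~\ref{hecke} for $\rho'=\rho/(eC_0^2)$. Put $\alpha=\theta/20$ and $\beta=\alpha/(4A)$. Let $R\ge1$ bound the word length on $F$. Let $\kappa$ and $s$ be given by Proposition~\ref{growth} for $(R,\alpha/4,\sigma/4)$. Choose an integer $Q\ge4/\sigma$ such that $\delta=1/Q$ satisfies
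\begin{equation}\label{delta}
15(2s+1)\delta/\beta<\sigma/4 ,
\end{equation}
and put $J=\lceil QA\rceil+1$. Finally, take $P$ large and $\eta$ small in terms of all these constants, and put $r=Q^J+P$.

Suppose that the set $\cA$ counted in the theorem has more than $N^\theta$ elements. After discarding some primes and relabelling, we have primes $P<p_0<\dots<p_{Q^J}\le N^\eta$ such that $np_i\in E\cap[1,N^2]$ for all $n\in\cA$ and all $i$. In particular $N$ is large. Let $n$ be uniform on $\cA$, and let $\tau$ be the random time for $N^2$. We abbreviate $g_{np_0}$, $\ga_{np_0}$ and $w_{np_0}$ to $g$, $\ga$ and $w$.

The linear map
$$\Phi_t=(np_0)^{-1/2}g(t)^{-1}a_t$$
sends $\Lam_{np_0}$ onto $\bZ^2$. For $i\ge1$, it sends $\Lam_{np_0p_i}=\Lam_{np_0}\cap\Lam_{np_i}$ onto a subgroup of index $p_i$, which we regard as a point $\xi_i(t)\in\bP^1(\bF_{p_i})$. Since $\Phi_{t+v}=\ga(t,v)\Phi_t$,
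\begin{equation}\label{equivariance}
\xi_i(t+v)=\ga(t,v)\xi_i(t).
\end{equation}

\emph{Step 1: choosing the number of primes.} For $1\le j\le J$ put
$$\xi^j(t)=(\xi_i(t))_{1\le i\le Q^j},\qquad L_j=\sum_{i=1}^{Q^j}\log p_i .$$
Let $V_j$ be the power of $2$ in $[3L_j,6L_j)$. The primes increase, so $L_j\le\delta L_{j+1}$ and $V_j$ divides $V_{j+1}$. The variable $\xi^j(\tau)$ takes at most $e^{2L_j}$ values. Define
$$\phi_j=\frac1{V_j}H\big(w(\tau,V_j)\mid\xi^j(\tau)\big)\in[0,A].$$
By the choice of $J$, there is $j<J$ with $\phi_j-\phi_{j+1}\le\delta$. Fix it, and write
$$L=L_{j+1},\qquad V=V_{j+1},\qquad\xi=\xi^{j+1}(\tau),\qquad w=w(\tau,V).$$
Note that $V\le6Q^J\eta\log N$. Hence replacing $\tau$ by $\tau+u$, where $0\le u\le V$, changes the law of $(n,\tau)$ by at most $Q^J\eta$ in total variation.

Cut $w$ into $V/V_j$ blocks $w(\tau+u,V_j)$. By \eqref{equivariance}, $\xi^j(\tau+u)$ is determined by $\xi^j(\tau)$ and the earlier blocks. By \eqref{fano}, for small $\eta$ and large $P$,
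$$H\big(w(\tau+u,V_j)\mid\xi^j(\tau+u)\big)\le V_j(\phi_j+\delta).$$
The chain rule now gives $H(w\mid\xi^j(\tau))\le V(\phi_j+\delta)$. Therefore
\begin{equation}\label{info1}
I(w;\xi)=H(w)-V\phi_{j+1}\le2L_j+V(\phi_j+\delta-\phi_{j+1})\le14\delta L .
\end{equation}

Put $v=\lfloor\kappa L\rfloor$ and $\ga=\ga(\tau,v)$. This matrix is determined by $w$, so $H(\ga\xi\mid w)=H(\xi\mid w)$. Also $\ga\xi=\xi^{j+1}(\tau+v)$, so \eqref{fano} gives $H(\ga\xi)\le H(\xi)+\delta L$. Hence
\begin{equation}\label{info2}
I(w;\ga\xi)\le15\delta L .
\end{equation}

\emph{Step 2: a lower bound for the entropy of $\xi$.} Apply Lemma~\ref{entropy} to the set $p_0\cA$, with $N^2$ and $\theta/2$ in place of $N$ and $\theta$. For small $\eta$ it gives $H(\ga)\ge\alpha v$.

Let $\cG$ be the event that $\ga$ takes a value whose probability is at most $e^{-\alpha v/2}$. There are at most $e^{\alpha v/2}$ other values, so
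$$\alpha v\le H(\ga)\le\log2+\Pr(\cG)Av+\alpha v/2 .$$
As $v$ is large, $\Pr(\cG)\ge\beta$. Conditionally on $\cG$, no value of $\ga$ has probability larger than $e^{-\alpha v/2}/\beta\le e^{-\alpha v/4}$.

By \eqref{condition}, \eqref{info1} and \eqref{info2}, both $I_\cG(w;\xi)$ and $I_\cG(w;\ga\xi)$ are at most $15\delta L/\beta$. The same then holds with $\ga$ in place of $w$. Apply Proposition~\ref{growth} to the conditional law of $(\ga,\xi)$, with $m=p_1\cdots p_{Q^{j+1}}=e^L$. Together with \eqref{delta} it gives
\begin{equation}\label{lower}
H_\cG(\xi\mid w)=H_\cG(\xi)-I_\cG(w;\xi)>(1-\sigma/2)L .
\end{equation}

\emph{Step 3: an upper bound.} We count the values of $\xi$ which can occur together with a given value of $w$. The lattice $\Theta=\Phi_\tau\Lam_n$ contains $\bZ^2$ with index $p_0$, so there are at most $p_0+1$ possibilities for it. Fix $w$ and $\Theta$. Let $g_*$ be the value of $g(\tau)$ at one fixed outcome with this word $w$.

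Consider any outcome with the given $w$ and $\Theta$, and let $1\le i\le Q^{j+1}$. The lattice $\Theta_i=\Phi_\tau\Lam_{np_i}$ has index $p_i$ in $\Theta$, and it determines $\xi_i(\tau)$ through $\Theta_i\cap\bZ^2$. For integers $0\le u\le V$,
$$a_u\,g(\tau)\Theta_i=(p_i/p_0)^{1/2}\Delta_{np_i}(\tau+u),\qquad\Delta_{np_i}(\tau+u)\in K_\rho .$$
Both $a_ug(\tau)$ and $a_ug_*$ are obtained from the same matrix $\ga(\tau,u)$ by multiplying on the left by an element of $\SL_2(\bR)$ of norm at most $C_0$. Hence
$$p_i^{-1/2}a_u\big(p_0^{1/2}g_*\Theta_i\big)\in K_{\rho'}\qquad\text{for all real }u\in[0,V].$$
Now $p_0^{1/2}g_*\Theta_i$ has index $p_i$ in the fixed unimodular lattice $p_0^{1/2}g_*\Theta$, and $V\ge3\log p_i$. By Lemma~\ref{hecke} there are at most $p_i^{1-\sigma}$ possibilities for $\Theta_i$.

Thus at most $(p_0+1)e^{(1-\sigma)L}$ values of $\xi$ occur with any given $w$. Since $\log(p_0+1)\le\log p_1\le\delta L\le\sigma L/4$, we obtain $H_\cG(\xi\mid w)\le(1-3\sigma/4)L$. This contradicts \eqref{lower}.
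\end{proof}

\section{Proofs of Theorems \ref{count}, \ref{shifted}}\label{sec count}
Let $r$ and $\eta$ be given by Theorem~\ref{bilinear} for $\theta=1/4$. Decrease $\eta$ so that $(r+1)\eta\le1/4$. We may assume that $N$ is large, and we put $z=N^\eta$. Implied constants in this section depend only on $M$ and $h$.

Call $n\le N$ \emph{rich} if $np\in E$ for more than $r$ primes $p\le z$. Summing Theorem~\ref{bilinear} over all choices of $r+1$ primes shows that at most $N^{1/2}$ integers are rich. Hence at most $N^{3/4}$ integers have the form $np$ with $n$ rich and $p\le z$. Every other $n$ gives at most $r$ elements $np$ of $E$ with $p\le z$. It follows that for every $y\ge1$,
\begin{equation}\label{saving}
|\{k\in E\cap[1,N]: k\text{ has a prime factor in }(y,z]\}|\le\frac{rN}{y}+N^{3/4}.
\end{equation}
The sieve bounds below are all cases of Brun's upper bound sieve \cite[Theorem 2.2]{HR}.

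\begin{proof}[Proof of Theorem~\ref{count}]
There are $O(N/\log N)$ integers $k\le N$ with no prime factor up to $z$. Write any other $k\in E\cap[1,N]$ as $np$, where $p$ is the largest prime factor of $k$ not exceeding $z$. Let $2^{j-1}<p\le2^j$. Then $n\le2^{1-j}N$, and $n$ has no prime factor in $(2^j,z]$. By the sieve, there are $O(j2^{-j}N/\log N)$ such $n$. Each of them which is not rich accounts for at most $r$ values of $k$. Altogether,
$$|E\cap[1,N]|\ll\frac N{\log N}+N^{3/4}+r\sum_{j\ge1}\frac{j2^{-j}N}{\log N}\ll\frac N{\log N}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{shifted}]
Take $y=(\log N)^2$, which we may assume exceeds $|h|$. By \eqref{saving}, there are $O(N/(\log N)^2)$ primes $p\le N$ for which $p+h$ lies in $E$ and has a prime factor in $(y,z]$.

Every other prime $p>z$ with $p+h\in E$ avoids one residue class modulo each prime up to $y$, and two classes modulo each prime in $(y,z]$. By the sieve, the number of such $p\le N$ is $O(N\log y/(\log z)^2)$. This is the required bound.
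\end{proof}

\section{Proof of Theorem \ref{progressions}}\label{sec progressions}
We use the $S$-arithmetic space of \cite[\S4]{EFS}. Let
$$G_f=\prod_{p\mid b}\PGL_2(\bQ_p),\qquad\Ga_b=\PGL_2(\bZ[1/b]),\qquad Y=(\PGL_2(\bR)\times G_f)/\Ga_b .$$
There is a proper map $\pi:Y\to X$ which commutes with $a_t$ and sends $(g,1)\Ga_b$ to $g\bZ^2$ for $g\in\SL_2(\bR)$. The following consequence of \cite[Theorem 1.1]{L1} is \cite[Theorem 4.2]{EFS}.

\begin{theorem}[Lindenstrauss]\label{rigidity}
Let $\nu$ be a probability measure on $Y$ which is invariant under $\{a_t\}_{t\in\bR}$ and under a noncompact closed subgroup of $G_f$. If $h_\nu(a_1)>0$, then $\pi_*\nu\ge c\,m_X$ for some $c>0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{progressions}]
Let $f=(1,\operatorname{diag}(b,1))$ and $y_n(t)=(a_{t-\frac12\log n}u_{nx},1)\Ga_b$. The matrix $\operatorname{diag}(b,1)$ lies in $\Ga_b$, equals $a_{\frac12\log b}$ in $\PGL_2(\bR)$, and conjugates $u_y$ to $u_{by}$. With \eqref{Delta} this gives
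$$\pi(y_n(t))=\Delta_n(t),\qquad a_sy_n(t)=y_n(t+s),\qquad fy_n(t)=y_{bn}(t).$$

Suppose that the theorem is false. Then for every $i$ there are $x_i$, $N_i\ge b^i$ and $\cA_i\subset[1,N_i]$ such that $|\cA_i|>N_i^\theta$ and $b^j\cA_i\subset E(x_i,M)$ for $0\le j\le i$. Choose $n\in\cA_i$ and $j\in\{0,\dots,i\}$ uniformly and independently, and let $\tau$ be the random time for $N_i^2$. Let $\nu_i$ be the law of $y_{nb^j}(\tau)$. These measures live on the compact set $\pi^{-1}(K)$, so along a subsequence they converge to a probability measure $\nu$. This measure is invariant under $a_1$ and $f$.

We claim that $\pi_*\nu$ has positive entropy. Partition $K$ into finitely many Borel cells whose boundaries in $K$ are $\pi_*\nu$-null. Make the cells so small that over each of them one can choose bases $\psi(\Delta)\in\SL_2(\bR)$ lying in a set of very small diameter. Then, whenever $\Delta$ and $a_1\Delta$ lie in $K$, the integer matrix $\psi(a_1\Delta)^{-1}a_1\psi(\Delta)$ depends only on their two cells.

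Consequently, the cells of $\Delta_{nb^j}(\tau),\dots,\Delta_{nb^j}(\tau+v)$ determine $\ga_{nb^j}(\tau,v)$ up to left and right factors from a fixed finite set. Fix $v$, and apply Lemma~\ref{entropy} to each of the sets $b^j\cA_i\subset[1,N_i^2]$. For large $i$, it shows that this sequence of cells has entropy at least $\theta v/20-O(1)$, where the constant depends on neither $v$ nor $i$. Letting $i\to\infty$ and then $v\to\infty$, we get $h_\nu(a_1)\ge h_{\pi_*\nu}(a_1)\ge\theta/20$.

The measure $\int_0^1(a_t)_*\nu\,dt$ therefore satisfies the hypotheses of Theorem~\ref{rigidity}. It has compact support and $m_X$ does not, which is a contradiction.
\end{proof}

Both Theorem~\ref{bilinear} and Theorem~\ref{progressions} compare exceptional multipliers whose ratio has small height. Large primes, and the values of a polynomial such as $n^2+1$, offer too few such pairs. The following questions therefore seem to need a new idea.

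\begin{question}
Do the primes form a Boshernitzan set? Does every set of polynomial size?
\end{question}

\begin{question}
Is there $c>0$, depending on $M$, such that $|E(x,M)\cap[1,N]|\ll N^{1-c}$?
\end{question}

\appendix
\section{Proofs of several lemmas}\label{appendix}

\begin{proof}[Proof of Lemma~\ref{bounded}]
Since $c(nx)\le M$, the classical estimates for convergents give $q_0$ such that $|q|\,|k-qnx|\ge1/(M+2)$ for all $k\in\bZ$ and $|q|\ge q_0$. A vector of $\Delta_n(t)$ has the form $n^{-1/2}(e^t(k-qnx),e^{-t}nq)$. If $|q|\ge q_0$, the product of its coordinates has absolute value at least $\rho^2$, so its norm is at least $\rho$. For the nonzero vectors with $|q|<q_0$, the number $|k-qnx|$ is bounded away from zero. All of these vectors are long once $t$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{hecke}]
Let $K'=K_{\rho/2}$, and let $S_T$ be the set of $z\in X$ with $a_sz\in K'$ for all $0\le s\le T$. We first recall why
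\begin{equation}\label{decay}
m_X(S_T)\ll e^{-cT}
\end{equation}
for some $c=c(\rho)>0$.

For every $z\in X$, the lattice $u_yz$ contains a vertical vector for a dense set of $y$, and its forward orbit then diverges. By compactness, there are $\eps,T_0>0$ such that for each $z\in K'$ there is an interval of length $\eps$ in $[0,1]$ on which $u_yz\notin S_{T_0}$.

Now fix any $z\in X$, and let $\Omega=\{y\in[0,1]:u_yz\in S_T\}$. We have $a_tu_ya_{-t}=u_{e^{2t}y}$. So if $y\in\Omega$ and $0\le t\le T-T_0$, the interval $[y,y+e^{-2t}]$ contains an interval of length $\eps e^{-2t}$ that misses $\Omega$. Hence every interval $U\subset[0,1]$ with $|U|\ge2e^{-2(T-T_0)}$ contains an interval of length $\eps|U|/2$ that misses $\Omega$. Subdividing repeatedly into $\lceil4/\eps\rceil$ equal parts shows that $\Omega$ has measure $O(e^{-cT})$. Integration over $z$ gives \eqref{decay}.

We may assume that at least one sublattice $\Delta'$ as in the lemma exists. Since $p\Delta\subset\Delta'$, the nonzero vectors of $a_s\Delta$ have norm at least $\rho p^{-1/2}$ for $0\le s\le3\log p$. We claim that $z_0=a_{s_0}\Delta\in K_1$ for some $s_0\in[0,2\log p]$. If not, then at each of these times there is a primitive vector shorter than $1$. It is unique up to sign, so by connectedness it comes from the same vector of $\Delta$ throughout. At time $\log p$ this vector has norm less than $2/p$, which is a contradiction for large $p$.

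Consider the Hecke operator $(T_p\varphi)(z)=\sum_{[z:z']=p}\varphi(p^{-1/2}z')$. On the functions of mean zero in $L^2(X)$ it has norm at most $2p^{3/4}$; this is the bound of Gelbart and Jacquet \cite{GJ}, see also \cite{COU}. Put $T=(\log p)/24$ and $B=\{g\in\SL_2(\bR):\|g-1\|\le e^{-2T}\}$. Since $z_0\in K_1$, we have $m_X(Bz_0)\gg e^{-6T}=p^{-1/4}$.

For $g\in B$ and $0\le s\le T$ we have $\|a_sga_{-s}\|\le2$. So for each sublattice $\Delta'$ counted in the lemma, $g\,p^{-1/2}a_{s_0}\Delta'\in S_T$. If there are $k$ such sublattices, then $T_p1_{S_T}\ge k$ on $Bz_0$. Taking $L^2$ norms on $Bz_0$ and using \eqref{decay},
$$k\le(p+1)\,m_X(S_T)+2p^{3/4}m_X(Bz_0)^{-1/2}\ll p^{1-c/24}+p^{7/8}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{subgroups}]
The first assertion follows from \cite[Lemma 6]{V}. For the second, put $d=d(S)$. The principal congruence subgroup $\Ga(3)$ is torsion free and has index $24$. Let $\Omega$ be the set of elements of the support of $\omega$ that lie in the preimage of $gS$ and in one fixed coset of $\Ga(3)$. It suffices to prove that $\omega(\Omega)\le\|\lambda(\omega)\|$.

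Fix $\ga_0\in\Omega$, and let $\ga,\ga'\in\ga_0^{-1}\Omega$. Modulo each prime $p\mid d$, these two matrices lie in a proper subgroup of $\SL_2(\bF_p)$. By Dickson's classification, such a subgroup lies in a Borel subgroup, lies in the normalizer of a torus, or has exponent dividing $120$. In each case $\ga^{120}$ and $\ga'^{120}$ have a common eigenvector over $\overline{\bF}_p$. The trace of their group commutator is therefore congruent to $2$ modulo $d$. Its absolute value is at most $2d^{0.96}$, so it equals $2$ when $P$ is large. Thus $\ga^{120}$ and $\ga'^{120}$ have a common complex eigenvector.

A nontrivial element of $\Ga(3)$ has the same eigenlines as its $120$th power. It has either a single rational eigenline or two irrational eigenlines which are Galois conjugate. It follows that all of $\ga_0^{-1}\Omega$ lies in the stabilizer $\Ga'$ of one line. The group $\Ga'$ is solvable, hence amenable, so the representation $\lambda'$ of $\Ga$ on $\ell^2(\Ga/\Ga')$ is weakly contained in $\lambda$. Therefore
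$$\omega(\Omega)\le\omega(\ga_0\Ga')=\langle\lambda'(\omega)\delta_{\Ga'},\delta_{\ga_0\Ga'}\rangle\le\|\lambda(\omega)\|.\qedhere$$
\end{proof}

\begin{thebibliography}{BBEK}

\bibitem[AG]{AG} M. Aka and S. Gonen Cohen, \emph{Equidistribution of Hecke neighbours and continued fraction patterns}, arXiv:2611.15558.

\bibitem[AS]{AS} M. Aka and U. Shapira, \emph{On the evolution of continued fractions in a fixed quadratic field}, J. Anal. Math. \textbf{134} (2018).

\bibitem[BBEK]{BBEK} D. Badziahin, Y. Bugeaud, M. Einsiedler and D. Kleinbock, \emph{On the complexity of a putative counterexample to the $p$-adic Littlewood conjecture}, Compos. Math. \textbf{151} (2015). Numbering as in arXiv:1405.5545.

\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\bF_p)$}, Ann. of Math. \textbf{167} (2008).

\bibitem[BGS]{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Affine linear sieve, expanders, and sum-product}, Invent. Math. \textbf{179} (2010).

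\bibitem[BL]{BL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. \textbf{233} (2003).

\bibitem[COU]{COU} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001).

\bibitem[EF]{EF} M. Einsiedler and A. Fish, \emph{Rigidity of measures invariant under the action of a multiplicative semigroup of polynomial growth on $\mathbb T$}, Ergodic Theory Dynam. Systems \textbf{30} (2010).

\bibitem[EFS]{EFS} M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[EK]{EK} M. Einsiedler and D. Kleinbock, \emph{Measure rigidity and $p$-adic Littlewood-type problems}, Compos. Math. \textbf{143} (2007).

\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).

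\bibitem[Ha]{Ha} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979).

\bibitem[HR]{HR} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

\bibitem[He]{He} H. A. Helfgott, \emph{Growth and generation in $\SL_2(\bZ/p\bZ)$}, Ann. of Math. \textbf{167} (2008).

\bibitem[J]{J} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. \textbf{317} (1990).

\bibitem[L1]{L1} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006).

\bibitem[L2]{L2} E. Lindenstrauss, \emph{Adelic dynamics and arithmetic quantum unique ergodicity}, Current Developments in Mathematics 2004, International Press, 2006.

\bibitem[MT]{MT} B. de Mathan and O. Teuli\'e, \emph{Probl\`emes diophantiens simultan\'es}, Monatsh. Math. \textbf{143} (2004).

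\bibitem[Sh]{Sh} I. D. Shkredov, \emph{On some results of Korobov and Larcher and Zaremba's conjecture}, arXiv:2603.14116.

\bibitem[T]{T} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi \textbf{4} (2016).

\bibitem[V]{V} P. P. Varj\'u, \emph{Expansion in $\SL_d(\mathcal O_K/I)$, $I$ square-free}, J. Eur. Math. Soc. \textbf{14} (2012). Numbering as in arXiv:1001.3664.

\bibitem[Z]{Z} X. Zhang, \emph{Expansion in $\SL_2(\bZ/q\bZ)$ and Zaremba's conjecture}, arXiv:2605.02518.

\end{thebibliography}
\end{document}
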